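\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\op}{\mathrm{Op}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sA}{\mathscr{A}}

\title{Stable observability and partial hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove stable observability for spin Hamiltonians over negatively curved surfaces: in the large spin limit, every sequence of eigensections charges every open subset of the energy surface. The proof joins a positive commutator argument at the Planck scale, valid for partially hyperbolic Hamiltonians, to a stable minimality theorem for the classical flow.
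\end{abstract}

\section{Introduction}

\subsection{Backgrounds}

When a geodesic flow is ergodic, most Laplace eigenfunctions equidistribute. This is quantum ergodicity (QE). Ma-Ma \cite{MM} and Ceki\'c-Lefeuvre \cite{CL} carried QE over to flat bundles of growing rank. Ben Ovadia-Ma-Rodriguez-Hertz \cite{BMR} then showed that it survives small perturbations of the operator. The perturbed operators are \emph{spin Hamiltonians}, and their classical flows are partially hyperbolic.

QE allows a density zero family of eigensections to avoid an open set altogether. For the Laplacian of a negatively curved surface, this was ruled out by Dyatlov-Jin \cite{DJ} and Dyatlov-Jin-Nonnenmacher \cite{DJN}. Here we rule it out for spin Hamiltonians over such surfaces. The conclusion concerns \emph{all} eigensections and \emph{all} small perturbations. It rests on an analytic theorem and a dynamical theorem, which we state first.

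\subsection{Semiclassical measures}

Let $Y$ be a closed manifold and $P$ a formally self-adjoint semiclassical differential operator on $Y$, with coefficients polynomial in $h$. Let $H$ be its principal symbol and $\phi_t$ the Hamiltonian flow of $H$.

A compact invariant set $W\subset T^*Y$ has \emph{simple fast directions} if there is a continuous invariant splitting $T(T^*Y)|_W=E^u\oplus E^c\oplus E^s$ with the following properties. The bundles $E^u,E^s$ are lines, and $E^c$ is the symplectic orthogonal of their sum. At each point of $W$ and for $t\geqslant0$,
\begin{equation}\label{ph}
\|D\phi_t|_{E^u}\|\geqslant C^{-1}e^{ct},\qquad \|D\phi_t|_{E^c\oplus E^s}\|\leqslant Ce^{-ct}\|D\phi_t|_{E^u}\|.
\end{equation}
The same holds for $\phi_{-t}$ with $u$ and $s$ exchanged. A \emph{fast arc} is a regular $C^1$ arc tangent to $E^u$, or one tangent to $E^s$.

\begin{theo}\label{tA}
Let $W'\subset\mathrm{int}\,W$ be compact invariant sets, where $W$ has simple fast directions. Let $\lambda_h$ be real and bounded, and let $u_h\in C^\infty(Y)$ satisfy, along a sequence $h\to0$,
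\begin{equation}\label{qm}
\|u_h\|_{L^2}=1,\qquad\|(P-\lambda_h)u_h\|_{L^2}=o\big(h/\log(1/h)\big).
\end{equation}
If $u_h$ has a nonzero semiclassical measure with support $K\subset\mathrm{int}\,W'$, then $K$ contains a fast arc.
\end{theo}

We assume no pinching, no bunching, and no regularity of the splitting beyond continuity. The dimension of $E^c$ is arbitrary.

\subsection{Minimal partially hyperbolic flows}

Let $X$ be a closed negatively curved surface and $\rho\colon\pi_1(X)\to\SU_{n+1}$, $n\geqslant1$, a representation with dense image. Put $N=\CP^n$. As in \cite{BMR}, the phase space is
\[
q^*T^*X=\pi_1(X)\backslash\big(T^*\widetilde X\times N\big),
\]
with the sum of the canonical and Fubini-Study forms. The Hamiltonian $|\xi|^2$ generates the horizontal geodesic flow. If $\sH$ is close to $|\xi|^2$, its flow $\psi_t$ is partially hyperbolic, with one-dimensional strong stable and unstable bundles. We again call arcs tangent to one of them fast.

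\begin{theo}\label{tB}
There are $k_0\in\mathbb N$ and $\varepsilon>0$ with the following property. Let $\sH$ be a smooth function on $\{|\xi|\leqslant3\}\subset q^*T^*X$ with $\|\sH-|\xi|^2\|_{C^{k_0}}\leqslant\varepsilon$, and let $E\in[\frac34,\frac54]$. Then a closed $\psi_t$-invariant subset of $\sH^{-1}(E)$ that contains a fast arc is equal to $\sH^{-1}(E)$.
\end{theo}

So every strong stable or unstable leaf has dense orbit. Ergodicity gives this only for almost every leaf, which would not suffice for Theorem \ref{tA}.

\subsection{Main result}\label{smain}

Let $S\subset\mathbb C^{n+1}$ be the unit sphere and
\[
Y=\pi_1(X)\backslash(\widetilde X\times S),\qquad F_p=\pi_1(X)\backslash\big(\widetilde X\times H^{(0,0)}(N,O_N(p))\big).
\]
Sections of $F_p$ are the functions on $Y$ that are, on each sphere, homogeneous holomorphic polynomials of degree $p$. An orthonormal basis of $\mathfrak g=\mathfrak{su}_{n+1}$ gives vector fields $\mathfrak a_j$ on $S$, and the spin operators are $S_j=-ih\mathfrak a_j$.

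A \emph{spin Hamiltonian} is a formally self-adjoint operator $P$ on $Y$ which, in flat local trivializations, is a finite sum of terms
\[
h^{l}\,c(x)\,(hD_x)^\gamma S_{j_1}\cdots S_{j_r},\qquad|\gamma|\leqslant2.
\]
For $h=1/p$ it restricts to an operator $P_p$ on $C^\infty(X,F_p)$. This class contains the Pauli-Schr\"odinger operators of \cite[\S\,5.2]{BMR}.

The principal symbol of $P$ is $H(x,\xi,\mathrm m(\zeta,\eta))$. Here $\mathrm m\colon T^*S\to\mathfrak g^*$ is the moment map and $H$ is polynomial in its last variable. Restricting that variable to the coadjoint orbit $N$ gives the classical Hamiltonian $\sH$ on $q^*T^*X$, see \S\,\ref{s5}. Fix a closed ball $\mathbb B\subset\mathfrak g^*$ containing $\mathrm m(\{|\eta|\leqslant3\})$. We say that $P$ is \emph{$\varepsilon$-small} if
\[
\|H-|\xi|^2\|_{C^{k_0}(\{|\xi|\leqslant3\}\times\mathbb B)}\leqslant\varepsilon.
\]
The degree in the spin and the terms of higher order in $h$ are unrestricted.

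For $\sA\in C_c^\infty(q^*T^*X)$, let $\op_{1/p}(T_{\sA,p})$ be the mixed quantization of \cite[\S\,3.1]{BMR}, that is, Berezin-Toeplitz quantization along $N$ followed by Weyl quantization on $T^*X$. A semiclassical measure of unit sections $u_p$ is a measure $\nu$ such that $\langle\op_{1/p}(T_{\sA,p})u_p,u_p\rangle\to\int\sA\,d\nu$ for all $\sA$, along a sequence $p\to\infty$.

\begin{theo}\label{tC}
Let $X$ and $\rho$ be as above. There is $\varepsilon>0$ such that every $\varepsilon$-small spin Hamiltonian has the following properties.
\begin{enumerate}
\item Any semiclassical measure of eigensections of $P_p$ with eigenvalues tending to $E\in[\frac34,\frac54]$ has support $\sH^{-1}(E)$.
\item Let $I\subset[\frac34,\frac54]$ be compact, and suppose that $\sA\in C_c^\infty(q^*T^*X)$ does not vanish identically on $\sH^{-1}(E)$ for any $E\in I$. Then there are $C,p_0$ such that for $p\geqslant p_0$, $\lambda\in I$ and $u\in C^\infty(X,F_p)$,
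\begin{equation}\label{obs}
\|u\|\leqslant C\|\op_{1/p}(T_{\sA,p})u\|+Cp\log p\,\|(P_p-\lambda)u\|.
\end{equation}
\end{enumerate}
\end{theo}

\begin{remark}
The theorem does not assert that all eigensections equidistribute. Our constants are not effective. The base must be a surface, because Theorem \ref{tA} requires the fast bundles to be lines.
\end{remark}

\subsection{An example}

Take $n=1$ and the genus two hyperbolic surface with dense holonomy of \cite[\S\,1.5]{BMR}. Let $Q$ be a small section of the flat bundle of real quadratic forms on $\mathfrak{su}_2^*$, and consider the quadrupole coupling
\[
P_p=p^{-2}\Delta^{F_p}+\sum_{j,l}Q_{jl}(x)S_jS_l.
\]
In general the spin exerts a force on the particle and its own motion is not isometric. Theorem \ref{tC} gives every open set of positions, directions and spins a positive share of the mass of every eigensection with eigenvalue near $1$, uniformly for large $p$.

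\subsection{Comparison with related work}

As in \cite{DJ,DJN}, the harmonic analysis input is the fractal uncertainty principle of Bourgain-Dyatlov \cite{BD}. Dyatlov-J\'ez\'equel \cite{DJe} and Athreya-Dyatlov-Miller \cite{ADM} found that it can be applied along a single fast direction, for cat maps and complex hyperbolic quotients. Fu-Gong-Wang \cite{FGW} obtained uniform control on flat Hilbert bundles over hyperbolic surfaces, with an application to the unperturbed mixed quantization. These works treat algebraic flows, or flows with two degrees of freedom. Our flows are neither, and their invariant bundles are in general only H\"older.

We use the uncertainty principle on a \emph{bounded} range of scales around $h^{1/2}$. An escape function carries the mass of $u_h$ to these scales, where the foliations become linear in the limit. No anisotropic calculus and no counting of words is needed. Applied to a Laplacian, Theorem \ref{tA} recovers the full support statements of \cite{DJ,DJN}, and it also applies to every metric $C^2$-close to a complex hyperbolic one. Escape functions at the scale $h^{1/2}$ appear in Sj\"ostrand-Zworski \cite{SZ}, and local Ehrenfest times in Rivi\`ere \cite{Ri} and \cite{DJN}.

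On the dynamical side, \cite{BMR} deduces ergodicity from Dolgopyat-Krikorian \cite{DK} and DeWitt \cite{DeW}. See \cite{DDZ,BZ} for recent results on random perturbations of rotations. The proof in \cite{BMR} uses both holonomies and discards null sets. In Theorem \ref{tB} only one holonomy is available, so we must work with positive words and with sets that may be null. Proposition \ref{pren} is an intersection property like that of a blender \cite{BDU,NP}, but it needs no hyperbolicity in the center. It uses Prouhet-Thue-Morse patterns in place of commutators, in the spirit of the inverse-free Solovay-Kitaev theorem \cite{BG}. The coding by a horseshoe is as in \cite{GT,NP}.

\section{Weyl quantization at the Planck scale}

In this section, we collect three tools. Our reference for the Weyl calculus is \cite{Zw}.

\subsection{The critical class}

Let $S_{1/2}$ consist of families $b=b_h$ on $T^*Y$, supported in a fixed compact set, with $|\partial^\gamma b|\leqslant C_\gamma h^{-|\gamma|/2}$ in charts. In Euclidean space, $\op_h(b)$ is unitarily equivalent to $\op_1(b(\sqrt h\,\cdot))$. It is therefore bounded on $L^2$ by finitely many seminorms of $b$ \cite[Theorem 4.23]{Zw}.

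Choose a partition of unity $\chi_i\geqslant0$ on $Y$ subordinate to charts, and real cutoffs $\chi_i'$ equal to $1$ near $\mathrm{supp}\,\chi_i$. On half-densities, set
\begin{equation}\label{Op}
\op(b)=\sum_i\chi_i'\,\op_h^{(i)}(\chi_ib)\,\chi_i',
\end{equation}
where $\op_h^{(i)}$ is Weyl quantization in the $i$-th chart.

\begin{lemma}\label{lcomm}
For $b$ in a bounded subset of $S_{1/2}$,
\[
\tfrac ih[P,\op(b)]=\op(\{H,b\})+O(h^{1/2})_{L^2\to L^2}.
\]
\end{lemma}

\begin{proof}
Let $f$ be a standard symbol. In the Weyl product of $f$ and $b$, the term and the remainder of order $l$ carry a factor $h^l$ and $l$ derivatives of $b$, so they are $O(h^{l/2})$. Even terms cancel in a commutator. Hence, in Euclidean space,
\begin{equation}\label{euc}
\tfrac ih[\op_h(f),\op_h(b)]=\op_h(\{f,b\})+O(h^{1/2}).
\end{equation}

Locally, a change of coordinates is a linear map composed with the time one map of a time-dependent vector field $v_t$. Linear maps preserve Weyl quantization. Applying \eqref{euc} to $f=v_t\cdot\xi$ and integrating in $t$, we see that Weyl quantization of $S_{1/2}$ is independent of the chart modulo $O(h^{1/2})$.

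Now apply \eqref{euc} to each term of \eqref{Op}. Derivatives of $\chi_i'$ contribute $O(h^\infty)$, and lower order terms of $P$ contribute $O(h^{1/2})$. The remaining error is $\sum_i\chi_i'\op_h^{(i)}(b\{H,\chi_i\})\chi_i'$. It is $O(h^{1/2})$ by chart independence, since $\sum\chi_i=1$.
\end{proof}

\subsection{Positivity}

The sharp G\aa rding inequality gives nothing in $S_{1/2}$. We replace it by a statement of limit operator type, compare \cite{RRS}.

\begin{lemma}\label{lpos}
Let $b_j$ be real symbols on $\R^{2r}$ with all derivatives bounded uniformly in $j$. Suppose that $\op_1(\beta)\geqslant0$ whenever $\beta$ is a locally uniform limit of translates $b_j(\cdot+w_j)$ along a subsequence. Then $\op_1(b_j)\geqslant-o(1)$.
\end{lemma}

\begin{proof}
Let $T_w$ be the Weyl translations, so that $T_w^*\op_1(b)T_w=\op_1(b(\cdot+w))$. Take $f\in C_c^\infty(\R^{2r})$ of $L^2$ norm one, supported in the ball of radius $\delta$, and put $A=\int f(v)T_v\,dv$. Conjugation by $T_w$ multiplies $T_v$ by a character in $w$. So Plancherel's theorem gives
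\begin{equation}\label{avg}
\frac1{(2\pi)^{2r}}\int T_wA^*\op_1(b_j(\cdot+w))AT_w^*\,dw=\int|f(v)|^2\op_1(b_j(\cdot+v))\,dv.
\end{equation}
The right side is $\op_1(b_j)+O(\delta)$.

The operator $A$ has a Schwartz symbol, so $A=A'A''$ with both factors Hilbert-Schmidt. If $b_j(\cdot+w_j)\to\beta$, the corresponding operators converge weakly, and they converge in norm after compression by the compact operator $A'$. By hypothesis and compactness, there are therefore $\varepsilon_j\to0$ with
\[
A'^*\op_1(b_j(\cdot+w))A'\geqslant-\varepsilon_j\quad\text{for all }w.
\]
Since $\int T_wA''^*A''T_w^*\,dw=(2\pi)^r\|A''\|_{\mathrm{HS}}^2$, the left side of \eqref{avg} is at least $-C_\delta\varepsilon_j$. Let $j\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Fractal uncertainty principle}

A set $Z\subset\R$ is \emph{$\nu_0$-porous on scales $a$ to $b$} if each interval $I$ with $a\leqslant|I|\leqslant b$ contains an interval of length $\nu_0|I|$ disjoint from $Z$.

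Let $\mathcal F_\hbar$ be the unitary semiclassical Fourier transform. By \cite{BD}, in the form of \cite[Proposition 2.9]{DJN}, there are $C,\beta>0$ depending only on $\nu_0$ such that $\|1_{Z}\mathcal F_\hbar1_{Z'}\|\leqslant C\hbar^\beta$ for all sets $Z,Z'$, bounded or not, that are $\nu_0$-porous on scales $\hbar$ to $1$.

We rescale with $\hbar=R^{-2}$, and use $\|\Pi+\Pi'\|\leqslant1+\|\Pi\Pi'\|$ for orthogonal projections. This gives the following statement.

\begin{prop}\label{pfup}
For every $\nu_0>0$ there is $R\geqslant1$ such that, if $Z,Z'\subset\R$ are closed and $\nu_0$-porous on scales $1/R$ to $R$, then $1_Z(x)+1_{Z'}(D_x)\leqslant\frac32$ on $L^2(\R)$.
\end{prop}

\section{Escape functions and semiclassical measures}

In this section, we prove Theorem \ref{tA}. We suppose that $K$ contains no fast arc. Fix a smooth function $a\geqslant0$, supported in $\mathrm{int}\,W$, with
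\begin{equation}\label{a}
\{a=0\}\cap W'=K.
\end{equation}
Write $E^{cs}=E^c\oplus E^s$ and $\Lambda=\frac12\log(1/h)$. Derivatives are taken in a fixed finite atlas.

\subsection{Local Ehrenfest time}

By \eqref{ph}, covectors annihilating $E^{cs}$ are contracted exponentially by the transpose of $(D\phi_s)^{-1}$. Average a smooth dual metric over a long time interval. We get a smooth metric near $W$ such that
\[
\kappa(z)=-\partial_s|_{s=0}\log\big|\theta_z\circ(D\phi_s(z))^{-1}\big|>0,\qquad z\in W,
\]
where $\theta_z$ is a unit covector annihilating $E^{cs}(z)$. The function $\kappa$ is continuous. Using Hilbert-Schmidt norms, define the smooth functions
\[
\sigma_t(z)=\log\|D\phi_t(z)\|,\qquad\kappa_t(z)=-\partial_s|_{s=0}\,\sigma_{t-s}(\phi_sz).
\]

\begin{lemma}\label{lder}
On $W$, for $t\geqslant s\geqslant0$, the following hold.
\begin{enumerate}
\item $\sigma_t-\sigma_s\geqslant c(t-s)-C$, and $\kappa_t\to\kappa$ uniformly as $t\to\infty$.
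\item Derivatives of order $l\geqslant1$ of $\phi_t$, $\sigma_t$ and $\kappa_t$ are $O_l(e^{l\sigma_t})$.
\item For unit $v\in E^{cs}$, we have $|D\phi_tv|+|\partial_v\sigma_t|\leqslant C(1+t)e^{-ct}e^{\sigma_t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{ph}, $e^{\sigma_t}$ is comparable to the multiplicative cocycle $\|D\phi_t|_{E^u}\|$. Thus $\|D\phi_{t-s}(\phi_sz)\|\asymp e^{\sigma_t(z)-\sigma_s(z)}$, which gives the first inequality. Also $e^{-\sigma_t}D\phi_t(z)=v_t\otimes\theta_z+o(1)$, with $v_t$ a unit vector. Since $\sigma_{t-s}(\phi_sz)=\log\|D\phi_t(z)(D\phi_s(z))^{-1}\|$, we get $\kappa_t\to\kappa$.

For the other claims we may take $t$ to be an integer. The chain rule gives $D^l\phi_{j+1}=D\phi_1\cdot D^l\phi_j+R_{l,j}$, where $R_{l,j}$ involves only lower derivatives of $\phi_j$. By induction on $l\geqslant2$, we have $|R_{l,j}|\leqslant Ce^{l\sigma_j}$. Hence
\[
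|D^l\phi_t|\leqslant C\sum_{j\leqslant t}e^{\sigma_t-\sigma_j}e^{l\sigma_j}\leqslant Ce^{l\sigma_t}.
\]
The bounds for $\sigma_t$ and $\kappa_t$ follow from their expressions in terms of $z$, $\phi_tz$ and $D\phi_t$.

For unit $v\in E^{cs}$ and $j\leqslant t$, we have $|D\phi_jv|\leqslant Ce^{-cj}e^{\sigma_j}\leqslant Ce^{-ct}e^{\sigma_t}$. The same recursion with $l=2$ gives $|D^2\phi_t(v,\cdot)|\leqslant Ce^{\sigma_t}\sum_{j\leqslant t}|D\phi_jv|$. This proves (3).
\end{proof}

\subsection{The escape function}

Let $J\geqslant1$ be a constant, to be chosen later. Take a smooth nonincreasing function $\chi_J$ equal to $1$ on $(-\infty,-J-1]$ and to $0$ on $[J+1,\infty)$, with $\chi_J'<0$ on $[-J,J]$. Set
\begin{align*}
g^+(z)&=\int_0^\infty a(\phi_tz)\,\chi_J(\sigma_t(z)-\Lambda)\,dt,\\
b^+(z)&=\int_0^\infty a(\phi_tz)\,|\chi_J'|(\sigma_t(z)-\Lambda)\,\kappa_t(z)\,dt.
\end{align*}
Both functions are smooth and supported in $\mathrm{int}\,W$. Where the integrands are nonzero, $e^{\sigma_t}\leqslant Ch^{-1/2}$. The first integral runs over $t\leqslant C\Lambda$, and the second over a time interval of bounded length. By Lemma \ref{lder}, $\Lambda^{-1}g^+$ and $b^+$ belong to $S_{1/2}$.

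Differentiating $g^+(\phi_sz)=\int_s^\infty a(\phi_tz)\chi_J(\sigma_{t-s}(\phi_sz)-\Lambda)\,dt$ at $s=0$ gives, for small $h$,
\[
\{H,g^+\}=b^+-a.
\]
By \eqref{qm}, $h^{-1}\langle[P,\op(g^+)]u_h,u_h\rangle\to0$. Since $a$ vanishes on $K$, Lemma \ref{lcomm} shows that $\langle\op(b^+)u_h,u_h\rangle\to0$. Define $b^-$ in the same way for the reversed flow. Then
\begin{equation}\label{nomass}
\big\langle\op(b^++b^-)u_h,u_h\big\rangle\longrightarrow0.
\end{equation}

\subsection{Limit symbols}

At each $z\in W$ choose $e^u\in E^u(z)$ and $e^s\in E^s(z)$ with symplectic product $1$. We take their lengths bounded above and below, uniformly in $z$.

\begin{prop}\label{plim}
There is $\nu_0>0$ with the following property. For each $R\geqslant1$ and each sufficiently large $J$, there is $c_1>0$ such that the following holds. Suppose that, in a chart and along a subsequence, $z_h\to z\in W$ and $b^+(z_h+\sqrt h\,\cdot)\to\beta^+$ locally uniformly. Then:
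\begin{enumerate}
\item $\beta^+$ is nonnegative and is constant along $E^{cs}(z)$;
\item if $z\in\mathrm{int}\,W'$, the set $\{s\in\R:\beta^+(se^u)\leqslant c_1\}$ is $\nu_0$-porous on scales $1/R$ to $R$.
\end{enumerate}
The same holds for $b^-$, with $u$ and $s$ exchanged.
\end{prop}

\begin{proof}
Let $b^0$ be the integral defining $b^+$, with the factor $\kappa_t$ omitted. Only times $t\geqslant c\Lambda$ contribute. Hence $\beta^+$ is $\kappa(z)$ times the limit of $b^0(z_h+\sqrt h\,\cdot)$. By Lemma \ref{lder}, $\sqrt h\,Db^0$ is bounded, and it tends uniformly to zero on unit vectors of $E^{cs}$. It vanishes outside $W$. The continuity of $E^{cs}$ now gives (1).

For (2), take an interval of center $s_0$ and length $\ell\in[1/R,R]$. Put
\[
\gamma_h(s)=z_h+\sqrt h\,(s_0+\ell s)e^u,\qquad|s|\leqslant\tfrac12.
\]
This segment lies in $W'$ for small $h$. Let $c_0$ be a small constant independent of $R$, and choose $t_h$ so that $\sqrt h\,\ell\,e^{\sigma_{t_h}(\gamma_h(0))}=c_0$. By Lemma \ref{lder}(2), the functions $e^{-\sigma_t}$ have uniformly bounded derivatives. So, if $c_0$ is small enough, along the whole segment
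\begin{equation}\label{level}
\big|\sigma_{t_h}-\Lambda-\log(c_0/\ell)\big|\leqslant1.
\end{equation}

It follows that the curves $\phi_{t_h}\circ\gamma_h$ have speed bounded above and below and have bounded second derivative. These bounds do not depend on $R$. By \eqref{ph}, the angle between their tangents and $E^u$ tends to zero. A subsequence converges in $C^1$ to a curve in $W'$ tangent to $E^u$, with the same bounds and with Lipschitz derivative.

Such curves form a compact family. By \eqref{a} and our assumption on $K$, the function $a$ vanishes identically on none of them. So there are $\nu_0,c_2>0$, independent of $R$ and $J$, such that $a\geqslant3c_2$ on a parameter interval of length $\nu_0$ of each curve.

For $s$ in this interval and small $h$, we have $a(\phi_t\gamma_h(s))\geqslant c_2$ whenever $|t-t_h|\leqslant c_3$, with $c_3>0$ fixed. If $J\geqslant\log R+C$, then \eqref{level} gives $|\sigma_t-\Lambda|\leqslant J$ at these points. Hence $b^+(\gamma_h(s))$ is bounded below by a positive constant depending only on $J$ and the fixed data. Passing to the limit proves (2).
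\end{proof}

\subsection{Proof of Theorem \ref{tA}}

Take $\nu_0$ from Proposition \ref{plim}, then $R$ from Proposition \ref{pfup}, and then $J$ and $c_1$ for both $b^+$ and $b^-$. Choose $\chi\in C_c^\infty(\mathrm{int}\,W')$ with $0\leqslant\chi\leqslant1$ and $\chi=1$ on $K$. We claim that
\begin{equation}\label{lower}
\op\big(b^++b^--\tfrac12c_1\chi\big)\geqslant-o(1).
\end{equation}

We apply Lemma \ref{lpos} to each term of \eqref{Op}, after rescaling by $\sqrt h$. A nonzero limit symbol is based at a point $z\in W$, and has the form
\[
\chi_i(z)\big(\beta^++\beta^--\tfrac12c_1\chi(z)\big).
\]
Choose linear symplectic coordinates in which $e^u=\partial_{x_1}$, $e^s=\pm\partial_{\xi_1}$, and $E^c(z)=\{x_1=\xi_1=0\}$. By Proposition \ref{plim}(1), $\beta^+$ is a function of $x_1$ and $\beta^-$ is a function of $\xi_1$. By metaplectic covariance, $\op_1(\beta^++\beta^-)$ is unitarily equivalent to
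\[
\beta^+(x_1)+\beta^-(D_{x_1})\geqslant0.
\]
If $\chi(z)\neq0$, the sets $Z^\pm=\{\beta^\pm\leqslant c_1\}$ are porous. Proposition \ref{pfup} then gives
\[
\beta^+(x_1)+\beta^-(D_{x_1})\geqslant c_1\big(2-1_{Z^+}(x_1)-1_{Z^-}(D_{x_1})\big)\geqslant\tfrac12c_1.
\]
So all limit operators are nonnegative, and \eqref{lower} follows.

Test \eqref{lower} on $u_h$ and use \eqref{nomass}. We find that the semiclassical measure has mass zero, a contradiction.\qed

\section{Stable minimality}

In this section, we prove Theorem \ref{tB}. We treat unstable arcs; the same proof applies to the reversed flow. Radial projection identifies $\sH^{-1}(E)$ with the unit level of $|\xi|$. After a constant change of time, $\psi_t$ is then close to the horizontal geodesic flow.

\subsection{Unperturbed dynamical system}

Fix a primitive closed geodesic, of class $\gamma_0\in\pi_1(X)$. Each $\beta\notin\langle\gamma_0\rangle$ gives a homoclinic geodesic, whose lift joins the repelling point of $\gamma_0$ to the image under $\beta$ of its attracting point. Choose finitely many $\beta$, in distinct double cosets of $\langle\gamma_0\rangle$, which together with $\gamma_0$ generate $\pi_1(X)$.

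Apply the Birkhoff-Smale construction \cite[\S\,6.5]{KH} to these orbits. We get a small transversal $D=[-1,1]^2$, with coordinates $(u,s)$, and maps $g_1,\dots,g_m$ induced by the geodesic flow on disjoint strips of $D$. They form a horseshoe: they expand $u$, contract $s$, and satisfy the cone conditions, each strip crosses $D$ in the $s$-direction, and its image crosses $D$ in the $u$-direction.

The corresponding loops have classes $\gamma_0$ and $\gamma_0^{j}\beta\gamma_0^{j'}$, so they generate $\pi_1(X)$. In the flat trivialization over $D$, the horizontal geodesic flow induces maps $g_i\times\rho_i$, and the $\rho_i$ generate a dense subgroup of $\SU_{n+1}$. A closed subsemigroup of a compact group is a group. Hence \emph{positive} words in the $\rho_i$ are dense.

The weak stable and unstable foliations of the geodesic flow are minimal. By compactness there is $L$ such that every strong unstable arc of length $L$ contains a subarc which slides along the flow, in bounded time, onto a curve crossing $D$ in the $u$-direction near its center. The same holds for stable arcs and the $s$-direction.

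\subsection{Perturbed dynamical system}

For small $\varepsilon$, the flow $\psi_t$ induces symplectic maps $\Psi_i$ close to $g_i\times\rho_i$. The crossing properties persist, because strong arcs of bounded length stay close to unperturbed ones.

Let $\mathcal T$ be the compact space of left-infinite sequences in $\{1,\dots,m\}$, which we call \emph{pasts}. Write $\tau\sim_l\tau'$ if two pasts have the same last $l$ letters.

\begin{lemma}\label{lred}
There are $k_0$ and $\lambda\in(0,1)$ such that, for any $\delta>0$, the following holds when $\varepsilon$ is small. There are curves $\Gamma(\tau,x)\subset D\times N$, depending continuously on $(\tau,x)\in\mathcal T\times N$, and symplectomorphisms $F_{\tau,i}$ of $N$, with these properties.
\begin{enumerate}
\item $\Psi_i$ maps a subarc of $\Gamma(\tau,x)$ onto $\Gamma(\tau i,F_{\tau,i}x)$, and
\begin{equation}\label{F}
d_{C^3}(F_{\tau,i},\rho_i)\leqslant\delta,\qquad d_{C^3}(F_{\tau,i},F_{\tau',i})\leqslant\delta\lambda^l\ \text{ if }\tau\sim_l\tau'.
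\end{equation}
\item A closed invariant set containing an unstable arc contains some $\Gamma(\tau,x)$.
\item For each stable arc of length $L$ there is $y\colon\mathcal T\to N$ such that the orbit of the arc, over a bounded time, meets every $\Gamma(\tau,y(\tau))$, and
\begin{equation}\label{y}
d(y(\tau),y(\tau'))\leqslant\delta\lambda^l\ \text{ if }\tau\sim_l\tau'.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the graph transforms of the $\Psi_i$ on hypersurfaces $s=\varphi(u,x)$ over $[-1,1]\times N$. The $s$-direction is contracted, the $u$-direction is expanded, and the maps are almost isometric along $N$. By the $C^r$ section theorem \cite[\S\S\,3, 5]{HPS}, for any fixed $r$, with $k_0$ large and $\varepsilon$ small, the transforms contract in $C^0$ and keep $C^r$ norms uniformly bounded.

Each past therefore determines a limit graph $V_\tau$, and $\Psi_i$ maps the part of $V_\tau$ in the $i$-th strip onto $V_{\tau i}$. These graphs are $C^0$-close to the unperturbed ones, which do not depend on $x$. If $\tau\sim_l\tau'$, then $V_\tau$ and $V_{\tau'}$ are exponentially close in $l$. By interpolation, both statements hold in $C^{r-1}$. We fix $r$ large.

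The kernel of the symplectic form restricted to $V_\tau$ is a line field. Its integral curves, the characteristics, cross $D\times N$ in the $u$-direction and are parametrized by the slice $V_\tau\cap\{u=0\}$. This slice is a graph over $N$. Its symplectic form is close to the Fubini-Study form and cohomologous to it. Moser's construction identifies it symplectically with $N$, by a map close to the projection, with the same exponential dependence on $\tau$ after losing a few derivatives. Let $\Gamma(\tau,x)$ be the characteristic labeled by $x$.

The map $\Psi_i$ preserves characteristics, so it induces a symplectomorphism $F_{\tau,i}$ close to $\rho_i$. For $\tau\sim_l\tau'$, the distance in \eqref{F} is bounded both by a constant tending to zero with $\varepsilon$ and by $C\lambda_0^l$, with $\lambda_0<1$ fixed. Their geometric mean gives \eqref{F}, with $\lambda=\lambda_0^{1/2}$.

For (2), flow the arc forward until it has length $L$. The set then contains a curve crossing $D\times N$ and tangent to $E^u$ modulo the flow direction. Iterate this curve under $\Psi_1$ and take a limit. We obtain a crossing curve in the set, lying in $V_{\dots111}$ and still tangent to $E^u$ modulo the flow. Under backward iteration its tangents shrink at the strong rate, while vectors tangent to $V_{\dots111}$ grow at most at the center rate. Their symplectic product is invariant, hence zero. So the curve is a characteristic.

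For (3), the stable arc gives a curve crossing $D\times N$ in the $s$-direction, almost constant in $N$. It meets each $V_\tau$ transversally at one point. Let $y(\tau)$ be the label of the characteristic through that point. Then \eqref{y} follows as \eqref{F} did.
\end{proof}

\subsection{Positive words in the affine group}

Put $d=2n$ and $\varepsilon_0=1/(100d)$. Let $e_1,\dots,e_d$ be a real orthonormal basis of $\mathbb C^n$, let $\mathcal D=\{0,\pm e_1,\dots,\pm e_d\}$, and let $B_r$ be the ball of radius $r$ about $0$.

Fix $0<\alpha<\alpha'<2\alpha$ with $\alpha\leqslant\min(\varepsilon_0,10^{-7})$ and with $\alpha,\alpha',\pi$ rationally independent. Let $\mathcal G\subset\mathrm U_n$ be the open set of matrices whose eigenvalues all have argument in $(\alpha,\alpha')$.

\begin{lemma}\label{lrot}
There are a compact set $\mathcal G'\subset\mathcal G$ and a constant $C$ with the following properties.
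\begin{enumerate}
\item For $A\in\mathcal G$ and $K_0\geqslant2$, there is an integer $K\in[K_0,CK_0]$ with $A^K\in\mathcal G'$.
\item If $B\in\mathrm{Sp}(2n,\R)$ is at sufficiently small distance $\delta'$ from $\mathcal G'$, then $M^{-1}BM\in\mathcal G$ for a symplectic $M$ with $\|M-1\|\leqslant C\delta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A\in\overline{\mathcal G}$. The closure of $\{A^j:j\geqslant2\}$ is a compact group containing $A$, and equal eigenvalues of $A$ stay equal in it. Keep one eigenvalue for each of the endpoints $\alpha,\alpha'$ that occurs. By rational independence, the projection of the group to these eigenvalues is onto, hence open. So we can move them into the interval while keeping the others inside. Thus $A^j\in\mathcal G$ for some $j\geqslant2$. By compactness, we may take $j\leqslant C$ and $A^j$ in a fixed compact set $\mathcal G'\subset\mathcal G$. Iterating proves (1).

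In (2), $Z=\log B$ is the Hamiltonian matrix of a definite quadratic form. Therefore $Z(-Z^2)^{-1/2}$ is a compatible complex structure commuting with $B$. It depends smoothly on $B$ and equals $i$ on $\mathcal G'$. Choose $M$ conjugating it to $i$.
\end{proof}

The next lemma produces a much finer copy of the configuration $\mathcal D$ from positive words. What matters is that the gain in scale beats the length of the words.

\begin{lemma}\label{ldig}
For a sufficiently large integer $k$, put $\theta=(4\alpha)^k$ and $K_*=60^k$. Let $A\in\mathcal G$, and let $b_e\in\mathbb C^n$ satisfy $|b_e-e|\leqslant\varepsilon_0$ for $e\in\mathcal D$. Then there is $K\in[2,K_*]$, with $A^K\in\mathcal G'$, having the following property. For any $x,x'\in B_1$ there are sequences $(d^e_t)_{0\leqslant t<K}$ in $\mathcal D$, indexed by $e\in\mathcal D$, such that $d_0^e=0$ and
\begin{equation}\label{d1}
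\Big|A^Kx+\sum_tA^tb_{d^e_t}-x'-\theta e\Big|\leqslant\tfrac12\varepsilon_0\theta.
\end{equation}
Moreover, for any real $d\times d$ matrices $(Q_e)_{e\in\mathcal D}$,
\begin{equation}\label{d2}
\Big\|\sum_t\Ad(A^t)\big(Q_{d_t^e}-Q_{d^0_t}\big)\Big\|\leqslant\tfrac1{10}\max_{e'}\|Q_{e'}\|.
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof depend only on $d$ and $\alpha,\alpha'$. Let
\[
\mathcal B=\{t\geqslant1:\|A^t-1\|\leqslant\alpha/4\}.
\]
By the pigeonhole principle, $|\mathcal B\cap[1,T]|\geqslant cT-1$ for every $T$. So we can choose successively $m_1,\dots,m_k\in\mathcal B+1$ with distinct subset sums and $m_i\leqslant C3^i$. The polynomial
\[
\Pi_i(z)=\prod_{j\leqslant i}(1-z^{m_j})
\]
has $2^i$ nonzero coefficients, all $\pm1$, and degree at most $C3^k$. The singular values of $1-A^{m_j}$ lie in $[\alpha/2,3\alpha]$. Also $\|\Pi_k(\Ad A)\|\leqslant(6\alpha)^k$.

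We build the sequences from \emph{switches}. A switch occupies a window of $C3^k$ positions starting at some $t\in\mathcal B$. It has an order $i\in\{0,\dots,k\}$, a direction $l\in\{1,\dots,d\}$, and two settings.
\begin{itemize}
\item For $i=0$, we put $e_l$ or $-e_l$ at position $t$.
\item For $i\geqslant1$, we put $e_l$ at the positions $t+j$ for which the coefficient of $z^j$ in $\Pi_i$ is $+1$, or else at those for which it is $-1$.
\end{itemize}
All other positions carry $0$. A \emph{round} consists of $d$ switches of the same order, one in each direction. We use $19^k$ rounds of order $0$ and $9^k$ rounds of each order $1,\dots,k$. By the density of $\mathcal B$, disjoint windows for all of them fit in $[1,K_0)$, with $K_0\leqslant C57^k$. Choose $K$ by Lemma \ref{lrot}(1). Then $K\leqslant K_*$ for large $k$.

The vector $A^Kx+\sum_tA^tb_{d_t}$ equals $\Phi+\sum\pm v$. Here $\Phi$ is its average over all settings, and the sum has one term for each switch:
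\[
v=\tfrac12A^t(b_{e_l}-b_{-e_l})\ \text{ if }i=0,\qquad v=\tfrac12A^t\Pi_i(A)(b_{e_l}-b_0)\ \text{ if }i\geqslant1.
\]
With $\Pi_0=1$, the vector $v'=\Pi_i(A)^{-1}v$ is within $2\varepsilon_0$ of $e_l$ or of $e_l/2$. We bound $\Phi$ by summing the geometric series $\sum A^tb_0$ and adding the contributions of the switches. For large $k$ this gives
\[
|\Phi-x'|\leqslant2+4\varepsilon_0/\alpha+2\varepsilon_0d\,19^k+2kd\,18^k\leqslant19^k/8.
\]

Let $\varrho\in\mathbb C^n$. In one round, choose each sign to be that of $\mathrm{Re}\langle\varrho,v'\rangle$. Then
\[
\Big|\varrho-\sum\pm v'\Big|^2\leqslant|\varrho|^2-\tfrac12|\varrho|+4d^2.
\]
So the norm drops by at least $1/8$ if $|\varrho|\geqslant16d^2$, and otherwise it ends below $18d^2$. Hence $T$ rounds reduce any vector of norm at most $T/8$ to norm at most $18d^2$.

Start with the residual $x'-\Phi$ and set the switches in increasing order. At order $i$, measure the residual after applying $\Pi_i(A)^{-1}$. Passing from one order to the next multiplies this norm by at most $2/\alpha$, so $9^k$ rounds always suffice. Just before order $k$, add $\theta e$ to the residual. This is allowed because $|\Pi_k(A)^{-1}\theta e|\leqslant8^k$. The final residual is at most $18d^2(3\alpha)^k$, which proves \eqref{d1}.

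The sequences for different $e$ differ only in switches of order $k$. Changing one such switch changes the sum in \eqref{d2} by $\pm\Ad(A^t)\Pi_k(\Ad A)(Q_{e_l}-Q_0)$. The total is at most $2d(54\alpha)^k\max\|Q_{e'}\|$, which proves \eqref{d2}.
\end{proof}

\subsection{Renormalization along the fibre}

\begin{prop}\label{pren}
Given $\rho_1,\dots,\rho_m$ and $\lambda$ as above, there is $\delta>0$ with the following property. Suppose that symplectomorphisms $F_{\tau,i}$ satisfy \eqref{F} and that $y$ satisfies \eqref{y}. Let $\mathcal K\subset\mathcal T\times N$ be nonempty, closed, and mapped into itself by all the maps $(\tau,x)\mapsto(\tau i,F_{\tau,i}x)$. Then $(\tau,y(\tau))\in\mathcal K$ for some $\tau$.
\end{prop}

\begin{proof}
For a finite word $w$, let $F_{\tau,w}$ be the corresponding composition. A composition of at most $|w|$ maps, each $\delta$-close to an isometry in $C^3$, has $C^3$ norm at most $C|w|^2e^{C\delta|w|}$. Replacing the factors one at a time, we get
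\begin{equation}\label{past}
d_{C^2}(F_{\tau,w},F_{\tau',w})\leqslant C\delta\lambda^l|w|^Ce^{C\delta|w|}\quad\text{if }\tau\sim_l\tau'.
\end{equation}

Fix $k$ as in Lemma \ref{ldig} and put $R=10K_*$. Since $K_*^3\theta=(864000\alpha)^k$, we may take $k$ so large that
\begin{equation}\label{eff}
R^2K_*\theta\leqslant1/12.
\end{equation}
We then choose small constants $\eta$, $r_0$, $\delta$, in this order. Implied constants may depend on $k$. Put $\eta_j=2^{-j}\eta$ and $r_j=\theta^jr_0$. We work in a Darboux chart with unitary differential at its center $y_0$, where $y_0$ is any value of $y$.

\emph{The inductive statement.} For each $j\geqslant0$ we construct a word $z_j$, words $w^j_e$ $(e\in\mathcal D)$ ending in $z_j$, and a chart
\[
\iota_j(\zeta)=y_j+r_jM_j\zeta.
\]
Here $M_j$ is symplectic with $\|M_j^{\pm1}\|\leqslant2$, and $y_j$ is the value of $y$ at some past ending in $z_j$. We require affine maps $\zeta\mapsto A_e\zeta+b_e$ such that:
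\begin{enumerate}
\item[(a)] $A_0\in\mathcal G$, $\|A_e-A_0\|\leqslant\eta_j$, and $|b_e-e|\leqslant\varepsilon_0$;
\item[(b)] for every past $\tau$ ending in $z_j$, the map $\iota_j^{-1}F_{\tau,w_e^j}\iota_j$ is defined on $B_R$ and is within $\eta\eta_j$ of $A_e\zeta+b_e$ in $C^2(B_R)$;
\item[(c)] $\mathcal K$ contains a point $(\tau_j,x_j)$ with $\tau_j$ ending in $z_j$ and $x_j\in\iota_j(B_1)$.
\end{enumerate}

\emph{The initial step.} Let $z_0$ be empty, let $M_0=1$, and fix $A\in\mathcal G$. The stabilizer of $y_0$ in $\SU_{n+1}$ acts on the tangent space through all of $\mathrm U_n$. So, for small $r_0$, there are elements of $\SU_{n+1}$ whose expressions in the chart $\iota_0$ are within $\eta^2/2$ of $A\zeta+e$ in $C^2(B_R)$. Approximate them by nonempty positive words, of length at most some $\ell_0$ independent of $y_0$. For small $\delta$, this gives (a) and (b). Another word of bounded length moves a point of $\mathcal K$ into $\iota_0(B_1)$, which gives (c).

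\emph{Compositions.} Suppose that level $j$ has been constructed. Put $A=A_0$ and $Q_e=A_eA^{-1}-1$, and take $K$ from Lemma \ref{ldig}. To a sequence $(d_t)$ associate the word
\[
w=w^j_{d_{K-1}}\cdots w^j_{d_1}w^j_{d_0},
\]
read from left to right. If $\tau$ ends in $z_j$, so does the past at the start of each block. Orbits starting in $B_2$ stay in $B_R$ from one block to the next. Hence $f=\iota_j^{-1}F_{\tau,w}\iota_j$ satisfies, on $B_2$,
\begin{align}
f(\zeta)&=A^K\zeta+\sum_tA^tb_{d_t}+O(\eta_j),\label{f0}\\
Df(\zeta)&=\Big(1+\sum_t\Ad(A^t)Q_{d_t}\Big)A^K+O(\eta\eta_j),\label{f1}\\
\|D^2f(\zeta)\|&\leqslant2K\eta\eta_j.\label{f2}
\end{align}

The construction will give the words of level $j$ lengths between $K_1\cdots K_j$ and $\ell_0K_1\cdots K_j$, where $K_i\in[2,K_*]$ are the successive values of $K$. It will also give $|z_j|\geqslant2^{j-1}$ for $j\geqslant1$.

\emph{The next level.} Set $z_{j+1}=w^j_0$. Fix a past $\tau_*$ ending in $z_{j+1}$, and put $y_{j+1}=y(\tau_*)$ and $x_*=\iota_j^{-1}(y_{j+1})$. By \eqref{y}, we have $|x_*|\leqslant C\delta\lambda^{|z_j|}/r_j$. This is at most $1$ for all $j$, if $\delta$ is small.

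Apply Lemma \ref{ldig} with $x=x'=x_*$, and let $w_e^{j+1}$ be the word associated with $(d^e_t)$. It ends in $z_{j+1}$, because $d^e_0=0$. Let $f_e$ be the corresponding map for the past $\tau_*$.

The matrix $Df_0(x_*)$ is symplectic and within $O(\eta_j)$ of $A^K\in\mathcal G'$. By Lemma \ref{lrot}(2), there is a symplectic $M=1+O(\eta_j)$ with $M^{-1}Df_0(x_*)M\in\mathcal G$. Define
\[
\iota_{j+1}(\zeta)=\iota_j(x_*+\theta M\zeta),\qquad A_e'=M^{-1}Df_e(x_*)M,\qquad b_e'=\theta^{-1}M^{-1}\big(f_e(x_*)-x_*\big).
\]
Since $\sum\eta_j=2\eta$, the matrices $M_{j+1}=M_jM$ stay close to $1$.

By \eqref{f0} and \eqref{d1}, $|b_e'-e|\leqslant\varepsilon_0/2+O(\eta)$. By \eqref{f1} and \eqref{d2}, $\|A_e'-A_0'\|\leqslant\eta_j/10+O(\eta\eta_j)$. For small $\eta$, this gives (a) at level $j+1$.

In the new chart, the second derivative of $f_e$ on $B_R$ is at most $3K\theta\eta\eta_j$, by \eqref{f2}. Taylor's formula and \eqref{eff} show that the map is within $\eta\eta_{j+1}/2$ of $A_e'\zeta+b_e'$ in $C^2(B_R)$.

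Now let $\tau$ be any other past ending in $z_{j+1}$. We have $|w_e^{j+1}|\leqslant K_*\ell_0|z_{j+1}|$ and $|z_{j+1}|\geqslant2^j$. For small $\delta$, \eqref{past} shows that replacing $\tau_*$ by $\tau$ changes the rescaled map in $C^2$ by at most
\[
C\delta\lambda^{|z_{j+1}|/2}/r_{j+1}.
\]
The numerator decays doubly exponentially in $j$. So, if $\delta$ is small, this is at most $\eta\eta_{j+1}/2$ for every $j$. This gives (b).

Finally, apply Lemma \ref{ldig} with $x=\iota_j^{-1}(x_j)$, $x'=x_*$ and $e=0$. The associated word ends in $z_{j+1}$. By \eqref{f0} and \eqref{d1}, it sends $x_j$ into $\iota_{j+1}(B_1)$. This gives (c).

\emph{Conclusion.} Each $z_j$ is a suffix of $z_{j+1}$, and $|z_j|\to\infty$. So the $\tau_j$ converge to a past $\tau$. By \eqref{y}, both $y_j$ and $x_j$ converge to $y(\tau)$. Since $\mathcal K$ is closed, $(\tau,y(\tau))\in\mathcal K$.
\end{proof}

\subsection{Proof of Theorem \ref{tB}}

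Take $\delta$ from Proposition \ref{pren} and $\varepsilon$ from Lemma \ref{lred}. Let $\Omega\subset\sH^{-1}(E)$ be closed and invariant, and suppose that it contains an unstable arc. Put
\[
\mathcal K=\{(\tau,x):\Gamma(\tau,x)\subset\Omega\}.
\]
By Lemma \ref{lred}(1) and (2), this set satisfies the hypotheses of Proposition \ref{pren}. By Lemma \ref{lred}(3) and the invariance of $\Omega$, every strong stable arc of length $L$ meets $\Omega$.

Let $z\in\sH^{-1}(E)$ and $T>0$. Take the stable arc of length $L$ centered at $\psi_{-T}z$, and apply $\psi_T$ to it. We find a point of $\Omega$ within $Ce^{-cT}$ of $z$. Letting $T\to\infty$ gives $z\in\Omega$.\qed

\section{Moment map and observability}\label{s5}

In this section, we combine Theorems \ref{tA} and \ref{tB}. We use the notation of \S\,\ref{smain}.

\subsection{Reduction}

The flat structure gives $T^*Y=\pi_1(X)\backslash(T^*\widetilde X\times T^*S)$. The symbol $H$ depends on $(\zeta,\eta)\in T^*S$ only through the moment map. So, along each trajectory of $\phi_t$, the point $(\zeta,\eta)$ moves by a time-dependent element of $\SU_{n+1}$. In particular $|\eta|$ is conserved, and $\phi_t$ commutes with the Hopf circle action.

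For small $\varepsilon$, the sets
\[
W=\{|H-1|\leqslant\tfrac12,\ |\eta|\leqslant2\},\qquad W'=\{|H-1|\leqslant\tfrac13,\ |\eta|\leqslant\tfrac32\}
\]
are compact and invariant, and they lie in $\{\frac12\leqslant|\xi|\leqslant2\}$.

The unperturbed flow lifts to the geodesic flow times the identity of $T^*S$. It has one-dimensional strong stable and unstable bundles, and a center that grows at most linearly. By the cone criterion, $\phi_t$ has a splitting over $W$ satisfying \eqref{ph}, with center rates close to zero. Comparing rates shows that the center is symplectically orthogonal to the strong bundles. Thus $W$ has simple fast directions.

Let $\vartheta$ be the unit covector field on $S$ dual to the Hopf vector field, and put $\Sigma=\{\eta=\vartheta_\zeta\}\subset T^*Y$. This is an invariant circle bundle $\varpi\colon\Sigma\to q^*T^*X$. The form $d\vartheta$ is the pullback of the Fubini-Study form, so the symplectic form of $T^*Y$ restricts on $\Sigma$ to the pullback of that of $q^*T^*X$. We have $H|_\Sigma=\sH\circ\varpi$, and hence $\varpi\circ\phi_t=\psi_t\circ\varpi$ on $\Sigma$.

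The fibres of $\varpi$ are neither expanded nor contracted. Therefore a fast arc in $\Sigma$ projects to a regular arc whose tangents contract at the strong rate in one direction of time. The projection is thus a fast arc for $\psi_t$.

\subsection{Proof of Theorem \ref{tC}}

Let $h=1/p$, and let $u_p$ be unit sections of $F_p$ along a sequence $p\to\infty$, with
\begin{equation}\label{seq}
\lambda_p\to E\in[\tfrac34,\tfrac54],\qquad\|(P_p-\lambda_p)u_p\|=o\big(1/(p\log p)\big).
\end{equation}
We view them as functions on $Y$. Their semiclassical derivatives along $S$ are bounded in $L^2$, since they have degree $p$.

On $F_p$, a polynomial in the spin operators is a Toeplitz operator \cite[\S\,5.1]{BMR}. Its norm is at most the supremum of its symbol on $N$ plus $O(h)$. For small $\varepsilon$ and large $p$, the operators $P_p$ are therefore uniformly elliptic, and the semiclassical derivatives of $u_p$ along $X$ are bounded as well.

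After passing to a subsequence, $u_p$ has a semiclassical probability measure $\mu$ on $T^*Y$. It is invariant under $\phi_t$ and supported in $\{H=E\}$ \cite[Chapter 5]{Zw}. The functions $u_p$ satisfy the tangential Cauchy-Riemann equations on $S$ and have weight $p$ under the Hopf action. So $\mu$ is also supported in $\Sigma$. Its support $K$ thus lies in $\mathrm{int}\,W'$.

By the definition of Toeplitz quantization, $\langle\op_{1/p}(T_{\sA,p})u_p,u_p\rangle$ is the matrix element on $Y$ of the operator that quantizes $\sA(x,\xi,[\zeta])$ in $(x,\xi)$, with $\zeta$ as a parameter. Hence the semiclassical measure of $u_p$ on $q^*T^*X$ is $\nu=\varpi_*\mu$.

By Theorem \ref{tA}, $K$ contains a fast arc. So the closed invariant set $\mathrm{supp}\,\nu=\varpi(K)$ contains one too. By Theorem \ref{tB},
\begin{equation}\label{full}
\mathrm{supp}\,\nu=\sH^{-1}(E).
\end{equation}
This proves (1).

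If (2) fails, there is a sequence satisfying \eqref{seq}, with $E\in I$, such that $\|\op_{1/p}(T_{\sA,p})u_p\|\to0$. By the product formula for mixed quantization \cite[\S\,3.1]{BMR}, we get $\int|\sA|^2d\nu=0$. By \eqref{full}, $\sA$ vanishes on $\sH^{-1}(E)$, contrary to the assumption. This proves \eqref{obs}.\qed

\begin{thebibliography}{99}

\bibitem{ADM} J.~Athreya, S.~Dyatlov, and N.~Miller. Semiclassical measures for complex hyperbolic quotients. arXiv:2402.06477, 2024.

\bibitem{BMR} S.~Ben Ovadia, Q.~Ma, and F.~Rodriguez-Hertz. Mixed quantization and partial hyperbolicity. arXiv preprint, 2024.

\bibitem{BZ} T.~B\'enard and Z.~Zhang. Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime. arXiv:2605.27008, 2026.

\bibitem{BDU} C.~Bonatti, L.~J. D\'iaz, and R.~Ures. Minimality of strong stable and unstable foliations for partially hyperbolic diffeomorphisms. {\em J. Inst. Math. Jussieu}, 1:513--541, 2002.

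\bibitem{BG} A.~Bouland and T.~Giurgica-Tiron. Efficient universal quantum compilation: an inverse-free Solovay-Kitaev algorithm. arXiv:2112.02040, 2021.

\bibitem{BD} J.~Bourgain and S.~Dyatlov. Spectral gaps without the pressure condition. {\em Ann. of Math.}, 187:825--867, 2018.

\bibitem{CL} M.~Ceki\'c and T.~Lefeuvre. Semiclassical analysis on principal bundles. arXiv:2405.14846, 2024.

\bibitem{DeW} J.~DeWitt. Simultaneous linearization of diffeomorphisms of isotropic manifolds. {\em J. Eur. Math. Soc.}, 26:2897--2969, 2024.

\bibitem{DDZ} J.~DeWitt, D.~Dolgopyat, and Z.~Zhang. Ergodicity of (co)expanding on average random dynamical systems. arXiv:2605.21199, 2026.

\bibitem{DK} D.~Dolgopyat and R.~Krikorian. On simultaneous linearization of diffeomorphisms of the sphere. {\em Duke Math. J.}, 136:475--505, 2007.

\bibitem{DJe} S.~Dyatlov and M.~J\'ez\'equel. Semiclassical measures for higher-dimensional quantum cat maps. {\em Ann. Henri Poincar\'e}, 25:1545--1605, 2024.

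\bibitem{DJ} S.~Dyatlov and L.~Jin. Semiclassical measures on hyperbolic surfaces have full support. {\em Acta Math.}, 220:297--339, 2018.

\bibitem{DJN} S.~Dyatlov, L.~Jin, and S.~Nonnenmacher. Control of eigenfunctions on surfaces of variable curvature. {\em J. Amer. Math. Soc.}, 35:361--465, 2022.

\bibitem{FGW} X.~Fu, Y.~Gong, and Y.~Wang. Observability and semiclassical control for Schr\"odinger equations on non-compact hyperbolic surfaces. arXiv:2602.14316, 2026.

\bibitem{GT} V.~Gelfreich and D.~Turaev. Arnold diffusion in a priori chaotic symplectic maps. {\em Comm. Math. Phys.}, 353:507--547, 2017.

\bibitem{HPS} M.~W. Hirsch, C.~C. Pugh, and M.~Shub. {\em Invariant manifolds}. Lecture Notes in Mathematics 583. Springer, 1977.

\bibitem{KH} A.~Katok and B.~Hasselblatt. {\em Introduction to the modern theory of dynamical systems}. Cambridge University Press, 1995.

\bibitem{MM} M.~Ma and Q.~Ma. Semiclassical analysis, geometric representation and quantum ergodicity. {\em Comm. Math. Phys.}, 405:Paper No. 259, 2024.

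\bibitem{NP} M.~Nassiri and E.~R. Pujals. Robust transitivity in Hamiltonian dynamics. {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 45:191--239, 2012.

\bibitem{RRS} V.~Rabinovich, S.~Roch, and B.~Silbermann. {\em Limit operators and their applications in operator theory}. Birkh\"auser, 2004.

\bibitem{Ri} G.~Rivi\`ere. Entropy of semiclassical measures in dimension 2. {\em Duke Math. J.}, 155:271--335, 2010.

\bibitem{SZ} J.~Sj\"ostrand and M.~Zworski. Fractal upper bounds on the density of semiclassical resonances. {\em Duke Math. J.}, 137:381--459, 2007.

\bibitem{Zw} M.~Zworski. {\em Semiclassical analysis}. Graduate Studies in Mathematics 138. American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
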